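\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\PH}{\mathbf{PH}}
\newcommand{\sharpP}{\mathbf{\#P}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Cov}{\mathrm{Cover}}
\newcommand{\syn}{\mathrm{syn}}
\DeclareMathOperator*{\E}{E}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{On the Hardness of Approximate Fourier Sampling and BosonSampling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Several weak models of quantum computation cannot be simulated exactly by a
classical computer unless the $\PH$ collapses. To rule out simulation that is
only close in total variation distance, Aaronson and Arkhipov \cite{AA} and
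Fefferman and Umans \cite{FU} need a further conjecture, saying that certain
output probabilities are $\sharpP$-hard to approximate on average. These
conjectures remain open.

In this work we prove hardness of approximate sampling without them. We assume
instead that a classical pseudorandom generator is secure against
nondeterministic circuits, in the sense of Rudich \cite{Rud}. If \emph{any}
such generator exists, then Quantum Fourier Sampling is hard to approximate for
some Efficiently Specifiable polynomial. If syndrome decoding of random linear
codes gives such a generator, then \emph{BosonSampling}, in its original
single-photon form, is hard to approximate, and so are constant-depth circuits
on a planar grid. For codes with regular noise, these last two statements hold
even for a fixed constant total variation error.

What is gained by exchanging one assumption for another? We see three things:
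\begin{enumerate}
\item The new assumption concerns a classical problem studied for independent
reasons. It mentions no permanent, amplitude or quantum circuit. It asks only
for superpolynomial hardness, and no anti-concentration conjecture accompanies
it.
\item The proof does not pass through $\sharpP$. It uses the coins of a
classical sampler to certify that destructive interference has not occurred,
and hence that an equation has no solution.
\item The proof shows that BosonSampling can be programmed. A passive network
of polynomial size, fed with single photons, can measure the syndrome of any
binary linear code while keeping errors of equal syndrome able to interfere.
\end{enumerate}
\end{abstract}

\section{Introduction}

The case that quantum computers outperform classical ones rests on assumptions.
Shor's algorithm \cite{Shor} makes the case for universal quantum computers,
provided that factoring is hard. One would like an argument that applies to
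much weaker devices, and that does not depend on the structure of one
number-theoretic problem.

Sampling problems offer such an argument. Terhal and DiVincenzo \cite{TD},
Bremner, Jozsa and Shepherd \cite{BJS}, and Aaronson and Arkhipov \cite{AA}
showed that exact classical simulation of constant-depth circuits, of commuting
circuits, and of linear optics has implausible consequences. No physical device
is exact, so the question that matters is whether a classical algorithm can
come close in total variation distance.

Aaronson and Arkhipov reduced this question for linear optics to two conjectures
about the permanent of a Gaussian matrix. Bremner, Montanaro and Shepherd
\cite{BMS} gave a similar reduction for commuting circuits. Fefferman and Umans
\cite{FU} gave one for Quantum Fourier Sampling, with the permanent replaced by
any ``Efficiently Specifiable'' polynomial. In each case Stockmeyer's algorithm
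\cite{Sto} turns a sampler into an approximation of a typical output
probability, and one conjectures that this approximation is $\sharpP$-hard.

The anti-concentration half of the Aaronson--Arkhipov program was recently
settled by Koehler and Leung \cite{KL}. The hardness half is open. The best
reductions we know, due to Bouland, Datta, Fefferman and Hern\'andez
\cite{BDFH}, still need accuracy finer than a sampler provides, by a factor
$\exp(N^{\alpha})$ for $N$ photons and any fixed $\alpha>0$. Moreover, Aaronson
and Chen \cite{AC} showed that no relativizing argument derives approximate
hardness from the non-collapse of the $\PH$ alone.

In this work we start from a different assumption. Rudich \cite{Rud} introduced
\emph{super-bits}: pseudorandom generators whose outputs no small
nondeterministic circuit can reject noticeably more often than it rejects
random strings. He used them to extend the natural proofs barrier; see
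\cite{TZ} for their theory. Their one-sided variant, demi-bits, underlies
recent work on range avoidance and proof complexity \cite{CL,RWZ}. We show that
any super-bit makes Quantum Fourier Sampling hard. We then show that the
syndrome decoding generator \cite{FS,AFS}, if secure in this sense, makes
BosonSampling hard. To our knowledge, this is the first proof of hardness for
approximate BosonSampling from an assumption that does not refer to its output
probabilities.

Additionally, we mention the closest results that use generic assumptions.
Aaronson \cite{Aar} proved that Fourier sampling of a random oracle is hard even
for the $\PH$. Aaronson and Chen \cite{AC} obtained a sampling separation from
one-way functions, for algorithms with black-box access to a small circuit.
Cavalar et al.\ \cite{CGG} obtained one from quantum pseudorandom generators
secure against an $\mathbf{NP}$ oracle. In our results there is no oracle, the
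classical sampler sees the whole device, and the generator is classical.

\section{Overview}

\subsection{Our Goals}

We want to turn an approximate classical sampler into a solution of a classical
problem that is believed to be hard. The problem we choose is to certify, for a
typical string $s$, that $s$ is \emph{not} in the range of a given function.

Suppose a quantum device measures the value of the function on a superposition
of inputs, and then measures what remains in a way that hides the input. Suppose
also that we have planted a preimage of $s$ that we know. If it is the only one,
then each outcome with value $s$ has the probability contributed by that
preimage. If there is a second preimage, the two interfere, and some of these
outcomes become \emph{less} likely.

For a classical sampler, a lower bound on the probability of an outcome has a
short certificate, by the protocol of Goldwasser and Sipser \cite{GS}. So we can
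certify that no outcome has become less likely, and thus that there is no second
preimage. The sampler is never told $s$, so its errors affect few values of $s$.
(The upper bound protocol of Aiello and H{\aa}stad \cite{AH} does not achieve
this, because it needs a planted preimage that the prover cannot recognize.)

\subsection{Our Results}

The terms in the following statements are defined in Sections \ref{sec-prelim}
and \ref{sec-poly}. ``Secure'' means secure against polynomial-size
nondeterministic circuits.

\begin{theorem}\label{main-fourier}
Suppose some polynomial-time $g:\{0,1\}^n\to\{0,1\}^{n+1}$ is a secure
generator. Then there is a family of Efficiently Specifiable polynomials $Q$ for
which $\mathcal{D}_{Q,2}$ has no classical Sampler with error $10^{-7}/n$.
\end{theorem}

\begin{theorem}\label{main-boson}
Suppose the decoding generator is secure for regular noise of some block size.
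Then BosonSampling has no classical Sampler with error $2^{-57}$. Suppose
instead that it is secure for noise of some fixed weight $t(n)$. Then
BosonSampling has no classical Sampler for some inverse-polynomial error. Both
statements also hold for constant-depth nearest-neighbor circuits on a planar
grid.
\end{theorem}

In Sections \ref{sec-poly} and \ref{sec-fourier-hard} we prove Theorem
\ref{main-fourier}, using Simon's circuit \cite{Sim}. In Section \ref{sec-grid}
we isolate what Theorem \ref{main-boson} needs from a quantum device, and meet
this need in constant depth.

Linear optics is much harder to handle. The gates of Knill, Laflamme and Milburn
\cite{KLM} succeed together only with exponentially small probability, and an
approximate sampler can ignore that event. We need a network that works on
\emph{typical} outcomes. In Section \ref{sec-eraser} we build its basic
component, which we call an ``Eraser.'' It reveals the sum of the labels of a few
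photons, and we bound how much more it reveals. Its ancillas are single photons
obeying a suppression law \cite{Tic,Cre}, in the spirit of the boosted Bell
measurement of Ewert and van Loock \cite{EvL}. In Section \ref{sec-network} we
show that polynomially many Erasers together lose only a constant factor in the
ability of two inputs to interfere. The calculation resembles those for random
tensor networks \cite{Hay}.

In Section \ref{sec-hard} we give the reduction from decoding. In Section
\ref{sec-summary} we collect the results and say what they leave open.

\section{Preliminaries}\label{sec-prelim}

Logarithms are to base $2$, and $x_+=\max(x,0)$.

\subsection{Samplers and Generators}

\begin{definition}[Sampler]
A \emph{Sampler with error $\epsilon$} for a class of distributions is a family
of polynomial-size classical circuits which, given the description of a
distribution in the class and uniformly random bits, produces a sample within
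total variation distance $\epsilon$ of it.
\end{definition}

An algorithm whose running time is also polynomial in $1/\epsilon$, as in
\cite{AA,FU}, gives a Sampler for every inverse-polynomial $\epsilon$. Complex
numbers in a description are given to polynomially many bits.

\begin{definition}[Secure generator]
A generator is a family of distributions $\mathcal{G}_n$ on bit strings. A
nondeterministic circuit $C$ \emph{breaks} $\mathcal{G}_n$ if
\[
\Pr_{s\ \mathrm{uniform}}[C\text{ accepts }s]-\Pr_{s\sim\mathcal{G}_n}[C\text{ accepts }s]\geq 1/4 .
\]
The generator is \emph{secure} if no polynomial-size family of nondeterministic
circuits breaks $\mathcal{G}_n$ for all large $n$. A function $g$ defines the
generator $g(w)$, for uniform $w$.
\end{definition}

The order of the two terms matters, since guessing the seed gives an advantage
of the opposite sign. A super-bit must resist size $2^{n^{\alpha}}$ and advantage
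$2^{-n^{\alpha}}$ for some $\alpha>0$, so every super-bit is secure in our sense.

\begin{definition}[Decoding generator]\label{def-decoding}
Split the coordinates of $\F^n$ into blocks of a constant size $\beta$. We
consider two sets $\mathcal{E}$ of error vectors. Each comes with a distribution
$\mathcal{P}_0$ on $\F^n$ under which the blocks are independent.
\begin{enumerate}
\item \emph{Regular noise:} $\mathcal{E}$ consists of the vectors with exactly
one $1$ in each block, and $\mathcal{P}_0$ is uniform on $\mathcal{E}$.
\item \emph{Fixed weight:} $\beta=1$, $\mathcal{E}$ consists of the vectors of
weight $t$, where $0<t<n$, and under $\mathcal{P}_0$ each bit is $1$ with
probability $t/n$.
\end{enumerate}
Let $\pi$ be the common value of $\mathcal{P}_0(e)$ for $e\in\mathcal{E}$, and
let $r=\lceil\log(1/\pi)\rceil+30$. The \emph{decoding generator} outputs
$(H,He)$, for uniform $H\in\F^{r\times n}$ and uniform $e\in\mathcal{E}$.
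\end{definition}

Put $\gamma=|\mathcal{E}|\pi$. Then $\gamma=1$ for regular noise, and
$\gamma\geq 1/(n+1)$ for fixed weight. Our $r$ is just past the entropy of the
noise. Since an attacker may delete rows, security for any larger $r$ implies
security for this one.

\subsection{Certifying that One Distribution Covers Another}

We use the lower bound protocol in its nonuniform form, obtained by reducing the
error and fixing the verifier's coins.

\begin{fact}[Goldwasser and Sipser \cite{GS}]\label{gs}
There are nondeterministic circuits of size $\poly(S,1/\eta)$ that take a
nondeterministic circuit $C$ of size $S$ and an integer $t\geq1$, accept if $C$
accepts at least $t$ inputs, and reject if $C$ accepts at most $(1-\eta)t$ inputs.
\end{fact}

For distributions $\mathcal{B},\mathcal{P}$ and a number $K>0$, define
\[
\Cov_K(\mathcal{B},\mathcal{P})=\sum_y\min\bigl(\mathcal{B}(y),K\mathcal{P}(y)\bigr).
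\]
This is increasing in both distributions, so lower bounds suffice to certify it.

\begin{lemma}\label{cover}
Fix rational constants $0<\eta\leq\lambda\leq1$. There are polynomial-size
nondeterministic circuits that take circuits sampling $\mathcal{B}$ and
$\mathcal{P}$ and a rational $K$ in binary, accept if
$\Cov_K(\mathcal{B},\mathcal{P})\geq\lambda$, and reject if
$\Cov_K(\mathcal{B},\mathcal{P})\leq\lambda-\eta$.
\end{lemma}
\begin{proof}
Let both circuits use $p$ coins, write $K=K_1/K_2$, and put $M=K_22^p$. The
integers $M\mathcal{B}(y)$ and $MK\mathcal{P}(y)$ each count the accepted inputs
of a small circuit. Let $f(y)$ be their minimum. By Fact \ref{gs}, a small
nondeterministic circuit accepts a pair $(y,i)$, with $1\leq i\leq M$, when
$f(y)\geq i$, and rejects it when $f(y)\leq(1-\eta/3)i$. The number of accepted
pairs lies between $M\Cov_K$ and $M\Cov_K/(1-\eta/3)$. In the first case of the
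lemma it is at least $\lceil\lambda M\rceil$, and in the second it is at most
$(1-\eta/3)\lambda M$. Apply Fact \ref{gs} once more.
\end{proof}

\subsection{Linear Optics}

We use the polynomial formalism of \cite{AA}. Each mode is a variable. An
$N$-photon state is a homogeneous polynomial $\Psi=\sum_\alpha\Psi_\alpha
X^\alpha$ of degree $N$, with squared norm $\sum_\alpha|\Psi_\alpha|^2\alpha!$.
An interferometer replaces the variables by orthonormal linear forms in the
output variables, which preserves inner products. The outcome $\alpha$ of photon
counting has amplitude $\Psi_\alpha\sqrt{\alpha!}$.

\emph{BosonSampling} is the following class of distributions. The description is
a matrix $A$ with $N$ orthonormal columns, and the distribution is that of photon
counting on $\prod_{p=1}^N\bigl(\sum_iA_{ip}Y_i\bigr)$. Thus any product of
orthonormal linear forms, sent through any interferometer, is an instance.
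Changing $A$ by $\eta$ in operator norm changes the state by at most $N\eta$.

We close with the anti-concentration tool that we need.

\begin{fact}[Carbery and Wright {\cite[Theorems 7 and 8]{CW}}]\label{cw}
There is an absolute constant $C\geq1$ with the following property. Let $f$ be a
nonnegative real polynomial of degree at most $8$ in any number of variables,
distributed by a log-concave law, with $\E f>0$. Then
\[
\E f^3\leq C(\E f)^3,\qquad \E f^{-1/16}\leq C(\E f)^{-1/16}.
\]
\end{fact}

The second inequality comes from integrating their bound $\Pr[f\leq x\E
f]=O(x^{1/8})$. Suppose $f$ has degree at most $8$ in each of $j$ independent
groups of variables. Averaging over one group leaves a polynomial of the same
kind, so both inequalities then hold with $C^j$ in place of $C$.

\section{Interference Between Preimages as an Efficiently Specifiable Polynomial}
\label{sec-poly}

Following \cite{FU}, a homogeneous multilinear polynomial $Q$ in $\nu$ variables,
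with $m$ monomials and all coefficients $1$, is \emph{Efficiently Specifiable} if
the exponent vectors of its monomials are listed by an efficiently computable and
efficiently invertible map $[m]\to\{0,1\}^\nu$. The distribution
$\mathcal{D}_{Q,2}$ gives $y\in\{0,1\}^\nu$ the probability
\[
\frac{Q\bigl((-1)^{y_1},\dots,(-1)^{y_\nu}\bigr)^2}{2^\nu m}.
\]
A quantum computer samples it by applying Hadamard gates to the uniform
superposition of the exponent vectors.

Fix a polynomial-time $F:\{0,1\}^a\to\{0,1\}^b$, with $a\leq b$. We give every
string one extra, known preimage. Let $\mathcal{X}\subseteq\{0,1\}^{b+1}$ consist
of the strings $(0,s)$ and $(1,w,0^{b-a})$, and put $F'(0,s)=s$ and
$F'(1,w,0^{b-a})=F(w)$.

\begin{definition}[$Q_F$]
For $x\in\mathcal{X}$ and $u\in\{0,1\}^b$, let $v(x,u)=(x,u,\langle
u,F'(x)\rangle)\in\{0,1\}^{2b+2}$, with the inner product taken modulo $2$. The
polynomial $Q_F$ has one monomial for each $(x,u)$. Its exponent vector is
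$v(x,u)$ followed by the complement of $v(x,u)$.
\end{definition}

\begin{lemma}\label{simon}
$Q_F$ is Efficiently Specifiable. Let $\mathcal{P}$ be the distribution of the
XOR of the two halves of a sample from $\mathcal{D}_{Q_F,2}$. For
$d\in\{0,1\}^{b+1}$ and $s\in\{0,1\}^b$,
\[
\mathcal{P}(d,s,1)=\frac{1}{2^{b+2}|\mathcal{X}|}
\Bigl(\sum_{x:\,F'(x)=s}(-1)^{\langle d,x\rangle}\Bigr)^2 .
\]
\end{lemma}
\begin{proof}
Every monomial has degree $2b+2$ and displays its own index $(x,u)$, which proves
the first claim. At a point whose halves have XOR $(d,s,1)$, the value of $Q_F$ is
\[
\pm\sum_{x,u}(-1)^{\langle d,x\rangle+\langle u,s+F'(x)\rangle}
=\pm2^b\sum_{x:\,F'(x)=s}(-1)^{\langle d,x\rangle}.
\]
There are $2^{2b+2}$ such points, and $\nu=4b+4$ and $m=2^b|\mathcal{X}|$.
\end{proof}

\section{Classical Hardness of Quantum Fourier Sampling}\label{sec-fourier-hard}

We first show that a Sampler lets us certify that a typical string has no
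preimage.

\begin{lemma}\label{refuter}
Suppose $\mathcal{D}_{Q_F,2}$ has a Sampler with error $\epsilon$. Then there is
a polynomial-size nondeterministic circuit $C$ such that, for all but a
$48\epsilon$ fraction of $s\in\{0,1\}^b$, it accepts if $F^{-1}(s)$ is empty and
rejects if $|F^{-1}(s)|=1$.
\end{lemma}
\begin{proof}
Let $\mathcal{B}_s$ be uniform on the strings $(d,s,1)$, and let
$K=2|\mathcal{X}|\leq2^{b+2}$. If $F^{-1}(s)$ is empty, Lemma \ref{simon} gives
$\Cov_K(\mathcal{B}_s,\mathcal{P})=1$. If $|F^{-1}(s)|=1$, the two terms of the
sum cancel for half of all $d$ and agree for the rest, so
$\Cov_K(\mathcal{B}_s,\mathcal{P})=1/2$.

The Sampler gives a classically sampleable $\tilde{\mathcal{P}}$ with
$\|\tilde{\mathcal{P}}-\mathcal{P}\|_1\leq2\epsilon$. Replacing $\mathcal{P}$ by
$\tilde{\mathcal{P}}$ changes $\Cov_K$ by at most
$K\sum_d|\tilde{\mathcal{P}}(d,s,1)-\mathcal{P}(d,s,1)|$. The average of this over
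$s$ is at most $8\epsilon$, so it exceeds $1/6$ for at most a $48\epsilon$
fraction of $s$. Now use Lemma \ref{cover} with $\lambda=5/6$ and $\eta=1/6$.
\end{proof}

A generator may be far from injective, and then its range is too sparse for Lemma
\ref{refuter} to say anything about it. We handle this by testing every prefix of
the output, and by hashing the seed as in Impagliazzo and Levin \cite{IL}.

\begin{proof}[Proof of Theorem \ref{main-fourier}]
For $0\leq i\leq n+1$ and $\sigma\in\{0,1\}^i$, put
$L_i(\sigma)=2^i\Pr_w[g(w)_{\leq i}=\sigma]$. For uniform $s\in\{0,1\}^{n+1}$, the
sequence $L_i(s_{\leq i})$ is a nonnegative martingale starting at $1$. By Doob's
inequality, with probability at least $1/3$ it never exceeds $3/2$. For $s$ in the
range of $g$, it ends at $2$ or more. It at most doubles in a step, so some prefix
of such an $s$ has $2\leq L_i<4$.

For $1\leq i\leq n+1$ and $M\in\F^{(n+6)\times n}$, define
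\[
F(i,M,w)=\bigl(i,\,M,\,g(w)_{\leq i},\,(Mw)_{\leq n+6-i}\bigr).
\]
We write $i$ in $\lceil\log(n+1)\rceil$ bits and treat unused codes like $n+1$.
Let $Q=Q_F$. Suppose $\mathcal{D}_{Q,2}$ has a Sampler with error
$\epsilon=10^{-7}/n$, and let $C$ be given by Lemma \ref{refuter}.

Fix $i$ and $\sigma$, and write $L=L_i(\sigma)$. Choose $M$ and
$t\in\{0,1\}^{n+6-i}$ uniformly. Each of the $L2^{n-i}$ seeds with prefix $\sigma$
is a preimage of $(i,M,\sigma,t)$ with probability $2^{-(n+6-i)}$, and these
events are pairwise independent. So there is no preimage with probability at least
$1-L/64$, and there is exactly one with probability at least $(L/64)(1-L/64)$.

Call $\sigma$ \emph{bad} if the guarantee of Lemma \ref{refuter} fails for more
than a $1/640$ fraction of the pairs $(M,t)$. Let $b_i$ be the fraction of bad
strings of length $i$. Then
$\sum_ib_i\leq640\cdot2(n+1)\cdot48\epsilon\leq1/60$. Suppose $\sigma$ is not bad.
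If $L\leq3/2$, then $C$ accepts at least a $1-1.6/64$ fraction of the pairs. If
$2\leq L<4$, it accepts at most a $1-1.8/64$ fraction.

By Fact \ref{gs}, a polynomial-size nondeterministic test accepts in the first case
and rejects in the second. Accept $s$ if all its nonempty prefixes pass. A uniform
$s$ is accepted with probability at least $1/3-1/60$. The string $g(w)$ is accepted
only if it has a bad prefix with $L_i<4$, which has probability at most
$4\sum_ib_i\leq4/60$. The advantage is at least $1/4$, so $g$ is not secure.
\end{proof}

If $g$ is computed only by polynomial-size circuits, the same proof applies to the
sampling problem that takes a circuit for $F$ as its input. So any super-bit
separates $\mathbf{SampBQP}$ from $\mathbf{SampBPP}$.

\section{Sampling Syndromes on a Grid}\label{sec-grid}

The weaker models cannot evaluate an arbitrary $F$. We now state what we will ask
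of them instead. Fix a block size $\beta$, and let $r\leq\poly(n)$.

\begin{definition}[Syndrome device]\label{device}
A \emph{syndrome device} assigns to each $H\in\F^{r\times n}$ a set of outcomes $y$
and a function $\syn(y)\in\F^r$. To each $H$ and each string $\xi$ of $\poly(n)$
bits it assigns vectors $\varphi_e$, for $e\in\F^n$, indexed by the outcomes. For
all large $n$ we require:
\begin{enumerate}
\item The vectors $\varphi_e$ are orthonormal.
\item $\varphi_e(y)=0$ unless $\syn(y)=He$.
\item If $He=He'$, then $\E_\xi\sum_y|\varphi_e(y)|\,|\varphi_{e'}(y)|\geq1/4$, for
uniform $\xi$.
\end{enumerate}
Given also a unit vector $\psi_j$ indexed by $\F^\beta$ for each block $j$, the
\emph{output distribution} is
\[
\Pr[y]=\Bigl|\sum_e\Bigl(\prod_j\psi_j(e_j)\Bigr)\varphi_e(y)\Bigr|^2,
\]
where $e_j$ is the $j$-th block of $e$. Its description is $(H,\xi,\psi)$.
\end{definition}

Both of our devices split $H$ into local checks, much as in cryptography with
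constant input locality \cite{AIK}. Put $D=\max(4,\beta)$.

\begin{lemma}\label{grid}
From $H$ we can efficiently build a connected graph of degree at most $D$, on $V$
vertices with $n\leq V\leq\poly(n)$, having one \emph{input vertex} for each block.
Each edge $f$ carries a bit $x_f$. Each vertex $u$ has a value
\[
\Lambda_u(e,x)=\sum_{f\ni u}x_f\lambda_{u,f}+
\begin{cases}e_j&\text{if $u$ is the input vertex of block $j$,}\\0&\text{otherwise,}\end{cases}
\]
in $\F^D$, for fixed vectors $\lambda_{u,f}$, where $e_j$ is padded with zeros. The
list $\Lambda(e,x)$ of all the values satisfies:
\begin{enumerate}
\item $\Lambda(e,x)$ determines $He$, and for fixed $e$ it determines $x$.
\item If $He=He'$, there is an $x^*$ with $\Lambda(e',x+x^*)=\Lambda(e,x)$ for all $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a grid with vertices $(i,c)$, for $i\in[r]$ and $c\in[n]$. The edge entering
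$(i,c)$ from above carries $x^{\downarrow}_{i,c}$. For $i=1$, this edge comes from
the input vertex of the block containing $c$. The edge from $(i,c)$ to $(i,c+1)$
carries $x^{\to}_{i,c}$, and we put $x^{\to}_{i,0}=x^{\to}_{i,n}=0$. An input vertex
has the values $e_c+x^{\downarrow}_{1,c}$, for the coordinates $c$ of its block. The
vertex $(i,c)$ has the values
\[
x^{\downarrow}_{i,c}+x^{\downarrow}_{i+1,c}\quad(\text{omitted if }i=r),\qquad
x^{\to}_{i,c-1}+x^{\to}_{i,c}+H_{ic}x^{\downarrow}_{i,c}.
\]
Summing down a column gives $e_c+x^{\downarrow}_{i,c}$. Summing along row $i$ gives
$\sum_cH_{ic}x^{\downarrow}_{i,c}$. Together these give $(He)_i$. If $e$ is known,
they give the vertical bits, and partial row sums then give the horizontal bits.

For the second claim, put $\tilde e=e+e'$. Add $\tilde e_c$ to each
$x^{\downarrow}_{i,c}$, and add $\sum_{c'\leq c}H_{ic'}\tilde e_{c'}$ to each
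$x^{\to}_{i,c}$. The last sum vanishes at $c=n$, because $H\tilde e=0$.
\end{proof}

\begin{theorem}\label{shallow}
There is a syndrome device whose output distributions are produced by
constant-depth nearest-neighbor circuits on a planar grid, computable in
polynomial time from $(H,\psi)$.
\end{theorem}
\begin{proof}
Prepare block $j$ in the state $\psi_j$, and one qubit per edge in the state
$|+\rangle$. Compute each $\Lambda_u$ into fresh qubits with CNOT gates, and measure
these. Measure all the other qubits in the Hadamard basis. Every gate acts within
constant distance, so constant depth suffices.

The vectors $\varphi_e$ are images of orthonormal states, and the measured $\Lambda$
determines $He$. For fixed $e$, each possible value of $\Lambda$ comes from exactly
one $x$, so $|\varphi_e|$ is constant on the outcomes with a possible value. When
$He=He'$, the possible values for $e$ and $e'$ are the same. The sum in the third
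condition is then $1$.
\end{proof}

\section{The ``Eraser''}\label{sec-eraser}

In this section we build the optical component that will stand at each vertex of
the grid. Fix integers $k\geq2$ and $b\geq2$, and put $\delta=2^{-k}$ and $q=128k$.
Every mode has a \emph{label} in $\F^b$.

There are two kinds of input mode. The \emph{signal modes} are the pairs $(j,h)$,
with slot $j\in[k]$ and label $h$. At most $k$ photons will enter them. The other
modes belong to \emph{gadgets}. For each two-dimensional linear subspace, or
\emph{plane}, $\Pi=\{0,u,v,u+v\}$, there are $2kq$ gadgets on $\Pi$. A gadget has one
mode $X_h$ for each label $h\in\Pi$, and holds the state
\begin{equation}\label{gadget}
\Delta=\prod_{\chi}\Bigl(\frac12\sum_{h\in\Pi}\chi(h)X_h\Bigr)
=\frac1{16}\Bigl(\sum_hX_h^4-2\sum_{\{h,h'\}}X_h^2X_{h'}^2+8X_0X_uX_vX_{u+v}\Bigr).
\end{equation}
Here $\chi$ runs over the four characters of $\Pi$, so $\Delta$ is four single photons
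in orthonormal modes. In every monomial the labels sum to zero. Every monomial has
probability at least $1/16$. The last one, which we call \emph{mixed}, has
probability $1/4$.

The interferometer preserves labels, and scrambles the modes of each label. Let $N$
be $k$ plus the number of gadget photons, and let $m=4N^2/\delta$. Let $\mu$ be the
least power of two that is at least the number of input modes, and let $\mathsf{W}$
be a $\mu\times\mu$ Hadamard matrix with entries $\pm1$. Choose a uniformly random
injection $\iota$ from the input modes to $[\mu]$. For each input mode $i$ and each
$a\in[m]$, choose $(\zeta_{i,a,1},\zeta_{i,a,2})$ independently and uniformly from the
unit sphere of $\mathbb{C}^2$. A mode $i$ of label $h$ is sent to
\begin{equation}\label{scramble}
X_i\mapsto\frac1{\sqrt{m\mu}}\sum_{a\in[m]}\sum_{o\in\{1,2\}}\sum_{t\in[\mu]}
\zeta_{i,a,o}\,\mathsf{W}_{t,\iota(i)}\,Y_{h,a,o,t}.
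\end{equation}
These linear forms are orthonormal. Each single $\zeta_{i,a,o}$ is uniform on the unit
disc. The whole construction has size $\poly(2^k,2^b)$.

For a set $z$ of at most $k$ signal modes, let $c_z(y)$ be the amplitude of the outcome
$y$ when one photon enters each mode of $z$. Put $P_z(y)=|c_z(y)|^2$. The outcome
reveals the number of signal photons and the sum of their labels.

For $2\leq\ell\leq k$ and $\sigma\neq0$, let $\mathcal{U}(\ell,\sigma)$ be the family of
sets of $\ell$ signal modes whose labels are linearly independent and sum to $\sigma$.
The next lemma limits how well the outcome can tell two such sets apart.

\begin{lemma}\label{tail}
There is an absolute integer constant $C_0$ such that, with $T=2^{C_0k}$, all
$z,z'\in\mathcal{U}(\ell,\sigma)$ satisfy
\[
\E\sum_yP_z(y)\,\mathbf{1}\bigl[P_z(y)>T\,P_{z'}(y)\bigr]\leq\delta .
\]
The expectation is over the interferometer.
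\end{lemma}
\begin{proof}
The \emph{count vector} of a monomial records how many of its photons have each label.
Write $[h]$ for the count vector of one photon of label $h$. For linearly independent
$u,v$, a \emph{move} is a vector $\pm([u]+[v]-[u+v]-[0])$. A gadget on the plane of $u$
and $v$ makes either move if its mixed monomial is replaced by $X_u^2X_v^2$ or by
$X_0^2X_{u+v}^2$.

Adding up the labels of $z$ one at a time turns its count vector into
$[\sigma]+(\ell-1)[0]$ in $\ell-1$ moves. The same is true of $z'$. So the count vector
of $z$ minus that of $z'$ is a sum of $M=2\ell-2$ moves. Reserve for each move its own
list of $q$ gadgets on the appropriate plane.

\emph{Splitting the state.} Sort the monomials of the input state for $z$ by the
position $j_i$ of the first mixed gadget in the $i$-th list. Each $j=(j_1,\dots,j_M)$
with $\sum_ij_i\leq q$ defines a \emph{piece} of the state, and there are at most $2^q$
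pieces. The remainder has squared norm
\[
\Pr[\mathrm{Binomial}(q,1/4)<M]\leq e^{-q/32}\leq\delta/16 .
\]
So $c_z=\sum_ja_j+a_{\mathrm{rest}}$, where $a_j$ is the output of piece $j$. Write
$a'=c_{z'}$.

Call an outcome \emph{collision-free} if no two detected photons agree in both $h$ and
$a$. By Lemma \ref{second} in the Appendix, the other outcomes contribute at most
$N^2/m=\delta/4$ to the sum in the statement. Outcomes with
$|a_{\mathrm{rest}}|\geq|c_z|/2$ contribute at most $4\cdot\delta/16$. For any other
outcome, some $j$ has $|c_z|\leq2^{q+1}|a_j|$. If also $|c_z|^2>T|a'|^2$, then
\begin{equation}\label{pointwise}
|c_z|^2\leq T^{-1/32}\,|c_z|^{2+1/16}\,|a'|^{-1/16}
\leq T^{-1/32}\,2^{3(q+1)}\sum_j|a_j|^{2+1/16}\,|a'|^{-1/16}.
\end{equation}

\emph{Bounding one piece.} Fix $j$ and a collision-free $y$. Call a mode \emph{active}
if it lies in $z\cup z'$, or in one of the first $j_i$ gadgets of the $i$-th list for
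some $i$. Piece $j$ and the input state for $z'$ have the forms $\Phi\Psi$ and
$\Phi\Psi'$. Here $\Psi$ and $\Psi'$ involve only active modes, and $\Phi$ is the
product of the other gadgets.

Take any monomial of $\Psi$. The $j_i$-th gadget of list $i$ is mixed in it, so we can
replace $z$ by $z'$ and let these gadgets make the $M$ moves. This gives a monomial of
$\Psi'$ with the same count vector, and with probability at least $16^{-q}$. Hence every
count vector has at most $16^q$ times as much probability in $\Psi$ as in $\Psi'$.

Condition on $\iota$ and on the $\zeta$'s of the inactive modes, and let $v_y$ be the
conditional expectation of $|a'|^2$. By Lemma \ref{second}, the conditional expectation
of $|a_j|^2$ is at most $16^qv_y$. If $v_y=0$, then $a_j$ vanishes almost surely and can
be omitted from (\ref{pointwise}).

Otherwise, group the remaining variables by the gadget or signal mode they belong to.
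There are at most $q+2k$ groups. Both $|a_j|^2$ and $|a'|^2$ have degree at most $8$ in
each group, and a product of uniform laws on discs is log-concave. By Cauchy--Schwarz
and Fact \ref{cw}, conditionally,
\[
\E|a_j|^{2+1/16}|a'|^{-1/16}
\leq\bigl(\E|a_j|^{4+1/8}\bigr)^{1/2}\bigl(\E|a'|^{-1/8}\bigr)^{1/2}
\leq C^{q+2k}\,(16^qv_y)^{1+1/32}\,v_y^{-1/32}=2^{O(k)}v_y .
\]
Since $\sum_y\E v_y\leq1$, the right side of (\ref{pointwise}) contributes at most
$T^{-1/32}2^{O(k)}$ in all. This is at most $\delta/2$ when $C_0$ is large enough.
\end{proof}

The bound $T$ does not depend on $b$. We exploit this by making $b$ large. Symmetry will
then force the outcome probabilities of two typical inputs to be almost uncorrelated,
once a common factor is removed.

Fix $\ell$ and $\sigma$, write $\mathcal{U}=\mathcal{U}(\ell,\sigma)$, and let $\rho$ be
the average of $P_z$ over $z\in\mathcal{U}$. Consider the experiment in which we choose
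the interferometer and then draw $y$ from $\rho$. For each set $z$ of $\ell$ signal modes
with label sum $\sigma$, define the random variable
\[
w_z=\begin{cases}c_z(y)/\sqrt{\rho(y)}&\text{if }z\in\mathcal{U}\text{ and }P_z(y)\leq2T\rho(y),\\
0&\text{otherwise.}\end{cases}
\]
Call a pair $(z,z')$ of such sets \emph{generic} if their $2\ell$ labels span a space of
dimension $2\ell-1$. The only linear relation among the labels is then that all of them
sum to zero. In particular the labels are distinct, and $z,z'\in\mathcal{U}$.

\begin{theorem}[Eraser Theorem]\label{eraser}
Let $b\geq(C_0+3)k+1$. In the experiment above:
\begin{enumerate}
\item $1-2\delta\leq\E|w_z|^2\leq1$ for every $z\in\mathcal{U}$.
\item $\E|w_z|^2|w_{z'}|^2\leq2T$ for every pair.
\item $\bigl|\E|w_z|^2|w_{z'}|^2-1\bigr|\leq5\delta$ for every generic pair.
\end{enumerate}
\end{theorem}
\begin{proof}
If $P_z(y)>2T\rho(y)$, then at least half of all $z'\in\mathcal{U}$ have
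$P_{z'}(y)\leq2\rho(y)<P_z(y)/T$. Averaging Lemma \ref{tail} over $z'$ shows that such
outcomes have expected $P_z$-probability at most $2\delta$. This proves the first claim.
The second follows because $|w_{z'}|^2\leq2T$.

The experiment is invariant under permuting signal modes of the same label. It is also
invariant under applying to all labels an invertible linear map that fixes $\sigma$. These
symmetries carry any generic pair to any other. So $\E|w_z|^2|w_{z'}|^2$ has one value
$\Gamma$ on all generic pairs.

Let $f$ be the fraction of pairs in $\mathcal{U}^2$ that are not generic. Fix $z$, and
choose $\ell-1$ labels of $z'$ uniformly, which determines the last. These labels are
independent of each other and of those of $z$, except with probability at most $2^{2k-b}$.
When they are, $z'$ lies in $\mathcal{U}$ and the pair is generic. So $f\leq2^{2k-b}$, and
$2Tf\leq\delta$.

Let $\bar w$ be the average of $|w_z|^2$ over $\mathcal{U}$. Then $\bar w\leq1$ always, and
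$\E\bar w\geq1-2\delta$. Hence $(1-2\delta)^2\leq\E\bar w^2\leq1$. On the other hand,
$\E\bar w^2$ equals $(1-f)\Gamma$ plus a term between $0$ and $2Tf$. It follows that
$1-5\delta\leq\Gamma\leq1+\delta$.
\end{proof}

\section{Using Erasers to Sample Syndromes with Linear Optics}\label{sec-network}

\begin{theorem}[Optical Sampling Theorem]\label{optical}
There is a syndrome device whose output distributions are instances of BosonSampling,
computable in polynomial time from $(H,\xi,\psi)$.
\end{theorem}

We first describe the device. Take the graph of Lemma \ref{grid}, and set
\[
L=2\lceil8\log V\rceil,\qquad k=2DL+1,\qquad b_0=(C_0+6)k,\qquad b=D+b_0 .
\]
Place an independent Eraser with parameters $k$ and $b$ at each vertex. Since $k$ and $b$
are $O(\log n)$, the network has polynomial size. We view a label as a \emph{logical part}
in $\F^D$ followed by a \emph{mask} in $\F^{b_0}$.

Each edge $f$ gets $L$ pairs of photons, and one photon of each pair is \emph{marked}. Each
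of these photons is in a uniform superposition over an endpoint $u$ of $f$ and a mask. It
enters the Eraser at $u$ with logical part $\lambda_{u,f}$ if it is marked, and $0$
otherwise. Each block $j$ gets one photon, which enters the Eraser at its input vertex. Its
logical part is in the state $\psi_j$, and its mask is in uniform superposition.

Every photon has its own slot in each Eraser that it can enter. Finally, the coefficient of
each signal mode is multiplied by an independent uniform phase $\theta\in\{\pm1,\pm i\}$.
All the photons, including those of the gadgets, are in orthonormal modes, so this is an
instance of BosonSampling. We analyze it with the exact random choices of Section
\ref{sec-eraser}, and discretize them at the end.

\begin{proof}[Proof of Theorem \ref{optical}]
Throughout, $o(1)$ tends to zero with $n$, uniformly in all other data. Note that
$\delta\leq V^{-32}$.

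\medskip\noindent\emph{Step 1: The outcome reveals the syndrome.}
A \emph{configuration} $v$ specifies the signal mode occupied by each photon of an edge or
block. Let $\Omega_e$ be the set of configurations in which the block photons have logical
parts $e_j$. Its size $|\Omega|$ does not depend on $e$. Let $z_u(v)$ be the set of occupied
signal modes at $u$, and let $\theta(v)$ be the product of the phases of the occupied modes.
For an outcome $y=(y_u)_u$, put
\[
\varphi_e(y)=\frac1{\sqrt{|\Omega|}}\sum_{v\in\Omega_e}\theta(v)\prod_uc_{z_u(v)}(y_u).
\]
These are the outputs of orthonormal input states, and the output of the device is
$\sum_e\prod_j\psi_j(e_j)\varphi_e$, as required.

Let $x_f$ be the parity of the number of marked photons of $f$ at one endpoint. Since $L$ is
even, either endpoint gives the same bit. The logical parts at $u$ then sum to
$\Lambda_u(e,x)$. The outcome reveals the list $I=(\ell_u,\sigma_u)_u$ of signal photon
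numbers and label sums, which we call the \emph{invariants}. So it determines $He$. It remains
to prove the third condition of Definition \ref{device}. Fix $e\neq e'$ with $He=He'$.

\medskip\noindent\emph{Step 2: Matching the configurations of $e$ and $e'$.}
A pair of photons is \emph{split} if its members go to different endpoints. A configuration is
\emph{good} if every edge has at least $L/4$ split pairs, and the masks at every vertex have a
nonzero sum. By Hoeffding's inequality, the fraction of $\Omega_e$ that is not good is at most
$DVe^{-L/8}+V2^{-b_0}=o(1)$. In a good configuration, $2\leq\ell_u\leq k$ and $\sigma_u\neq0$.

Let $\mathcal{S}_e(I)$ be the set of good configurations in $\Omega_e$ with invariants $I$.
Take $x^*$ from Lemma \ref{grid}. On each edge with $x^*_f=1$, exchange the endpoints and masks
of the two photons in the first split pair. Also change the logical parts of the block photons
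from $e$ to $e'$. This adds $x^*$ to $x$, and preserves the number of photons and the masks at
every vertex. It is therefore a bijection from $\mathcal{S}_e(I)$ to $\mathcal{S}_{e'}(I)$. Put
$p_I=|\mathcal{S}_e(I)|/|\Omega|$, so that $\sum_Ip_I=1-o(1)$.

\medskip\noindent\emph{Step 3: Two random configurations are unrelated.}
Fix $I$ with $p_I>0$, and let $e''$ be $e$ or $e'$. Choose $v\in\mathcal{S}_e(I)$ and
$v'\in\mathcal{S}_{e''}(I)$ independently and uniformly. Let $\mathcal{A}$ be the set of edges on
which $v$ and $v'$ send every photon to the same endpoint. Let $\mathcal{N}$ be the set of
vertices at which $(z_u(v),z_u(v'))$ is not generic. We claim that, for all fixed sets
$\mathcal{A}_0$ and $\mathcal{N}_0$,
\begin{equation}\label{rare}
\Pr[\mathcal{A}_0\subseteq\mathcal{A},\ \mathcal{N}_0\subseteq\mathcal{N}]
\leq p_1^{|\mathcal{A}_0|}p_2^{|\mathcal{N}_0|},
\qquad p_1=2^{1-L/4},\quad p_2=2^{2k-b_0}.
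\end{equation}

Condition on $v$. In $v'$, condition on the bits $x_f$, on which pairs are split, and on the
endpoints of the unsplit pairs. The number of ways to choose masks consistent with $I$ depends
only on $I$. So the orientations of the split pairs are independent across edges, and on each
edge they are uniform subject to one parity constraint. Each edge thus lies in $\mathcal{A}$
independently, with probability at most $p_1$.

Next condition only on all the endpoints, in both configurations. The masks at different
vertices are independent. At $u$, the masks of $v$ are uniform subject to having a fixed nonzero
sum, and so are those of $v'$. That sum and $\ell_u-1$ masks from each configuration are linearly
independent, except with probability at most $p_2$. When they are, the pair is generic. This
proves (\ref{rare}).

Call $(v,v')$ \emph{clean} if $\mathcal{A}$ and $\mathcal{N}$ are empty. By (\ref{rare}), this has
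probability $1-o(1)$.

\medskip\noindent\emph{Step 4: Moments of the amplitudes.}
Keep $I$ fixed. Run the experiment of Theorem \ref{eraser} independently at each vertex, with
parameters $(\ell_u,\sigma_u)$. Put $w(v)=\prod_uw_{z_u(v)}$, and define
\[
G_e=\frac1{\sqrt{|\mathcal{S}_e(I)|}}\sum_{v\in\mathcal{S}_e(I)}\theta(v)w(v).
\]
Define $G_{e'}$ in the same way. We will show that
\begin{equation}\label{moments}
\E|G_e|^2=1-o(1),\qquad\E|G_e|^4\leq2+o(1),\qquad\E|G_e|^2|G_{e'}|^2\geq1-o(1).
\end{equation}
By symmetry, the first two then hold for $G_{e'}$ as well.

Averaging over the phases, $\E|G_e|^2$ is the mean of $\E|w(v)|^2$ over $v$. If $v$ belongs to a
clean pair, then every $z_u(v)$ lies in $\mathcal{U}(\ell_u,\sigma_u)$, so
$\E|w(v)|^2\geq(1-2\delta)^V$. Also $\E|w(v)|^2\leq1$ always. This gives the first estimate.

For the others, call two pairs in $\mathcal{S}_e(I)\times\mathcal{S}_{e''}(I)$ \emph{equivalent} if
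each photon occupies the same unordered pair of modes in both. Averaging over the phases gives
\begin{equation}\label{classes}
\E_\theta|G_eG_{e''}|^2=\frac1{|\mathcal{S}_e(I)|^2}\sum_{\text{classes }\mathcal{C}}\
\Bigl|\sum_{(v,v')\in\mathcal{C}}w(v)w(v')\Bigr|^2 .
\end{equation}

We bound the size $R(v,v')$ of the class of $(v,v')$. A member $(\tilde v,\tilde v')$ is obtained by
exchanging the two modes of some set $J$ of photons whose modes differ. Say that a photon
\emph{visits} $u$ if it is there in $v$ or in $v'$. At a vertex $u\notin\mathcal{N}$, the set
$z_u(\tilde v)$ is a subset of $z_u(v)\cup z_u(v')$ with label sum $\sigma_u$. By genericity it equals
$z_u(v)$ or $z_u(v')$. So $J$ contains either none or all of the photons that visit $u$.

An edge outside $\mathcal{A}$ has a photon that visits both endpoints. Hence the choice between none
and all is constant on each component of the graph with $\mathcal{A}$ and $\mathcal{N}$ deleted. There
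are at most $1+|\mathcal{A}|+D|\mathcal{N}|$ components. At most $k|\mathcal{N}|$ photons visit only
vertices of $\mathcal{N}$. Therefore
\[
R(v,v')\leq2^{1+|\mathcal{A}|+(D+k)|\mathcal{N}|}.
\]

Take $e''=e$. Apply Cauchy--Schwarz to each class in (\ref{classes}), then Theorem \ref{eraser} at each
vertex, and then (\ref{rare}):
\begin{align*}
\E|G_e|^4&\leq\E_{v,v'}\bigl[R(v,v')\,(1+5\delta)^V(2T)^{|\mathcal{N}|}\bigr]\\
&\leq2(1+5\delta)^V(1+2p_1)^{DV}\bigl(1+2^{D+k+1}Tp_2\bigr)^V=2+o(1).
\end{align*}
The last step uses $p_1\leq2V^{-4}$ and $2^{D+k+1}Tp_2=2^{D+1-3k}\leq\delta$.

Now take $e''=e'$. For a clean pair, $J$ is empty or contains every photon. The second case would put
$v'$ in $\mathcal{S}_e(I)$, which is impossible. So each clean pair is a class by itself. All the terms
of (\ref{classes}) are nonnegative, and hence
\[
\E|G_e|^2|G_{e'}|^2\geq\Pr[\text{clean}]\,(1-5\delta)^V=1-o(1).
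\]
This proves (\ref{moments}).

\medskip\noindent\emph{Step 5: The overlap.}
By (\ref{moments}), $\E\bigl(|G_e|^2-|G_{e'}|^2\bigr)^2\leq2+o(1)$. So
\[
\E|G_e||G_{e'}|\geq\E\min\bigl(|G_e|^2,|G_{e'}|^2\bigr)
=\tfrac12\E\Bigl(|G_e|^2+|G_{e'}|^2-\bigl||G_e|^2-|G_{e'}|^2\bigr|\Bigr)
\geq1-\tfrac1{\sqrt2}-o(1).
\]
For an outcome $y$ with invariants $I$, let $\rho_u$ be the distribution $\rho$ at the vertex $u$, and put
\[
\tilde\varphi_e(y)=\Bigl(p_I\prod_u\rho_u(y_u)\Bigr)^{1/2}G_e ,
\]
which we take to be zero if the bracket is zero. Define $\tilde\varphi_{e'}$ likewise. Then
\[
\E\sum_y|\tilde\varphi_e(y)||\tilde\varphi_{e'}(y)|=\sum_Ip_I\E|G_e||G_{e'}|\geq1-\tfrac1{\sqrt2}-o(1).
\]
The number $\tilde\varphi_e(y)$ is the sum defining $\varphi_e(y)$ with some terms deleted. Which terms are
deleted does not depend on the phases, and distinct terms are orthogonal over the phases. Thus
\[
\E\|\varphi_e-\tilde\varphi_e\|^2=1-\E\|\tilde\varphi_e\|^2=1-\sum_Ip_I\E|G_e|^2=o(1),
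\]
and the same holds for $e'$. By Cauchy--Schwarz,
$\E\sum_y|\varphi_e(y)||\varphi_{e'}(y)|\geq0.29-o(1)$.

Finally we discretize, using rational points on the sphere. With $\poly(n)$ random bits $\xi$ we can generate
a network which, except with probability $o(1)$, is within $2^{-n}$ in operator norm of one with the exact
distribution. This changes each $\varphi_e$ by $o(1)$, and leaves the first two conditions intact.
\end{proof}

\section{The Hardness of Classically Sampling Syndromes}\label{sec-hard}

We now repeat the argument of Lemma \ref{refuter}, with a syndrome device in place of Simon's circuit. The
known preimage is planted by adding one column to the parity-check matrix.

\begin{theorem}[Consequences of a Sampler]\label{transfer}
Fix either noise model of Definition \ref{def-decoding}, and a syndrome device with the same block size. If
the output distributions of the device have a Sampler with error $\epsilon=2^{-56}\gamma^2$, then the decoding
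generator is not secure.
\end{theorem}
\begin{proof}
We are given $(H,s)$, with $H$ uniform. In the \emph{null case} $s$ is uniform. In the \emph{planted case}
$s=He_1$, for a uniform $e_1\in\mathcal{E}$.

\medskip\noindent\emph{The test.}
Choose $e_0\in\mathcal{E}$ uniformly, and put $h=s+He_0$. Extend $H$ to a matrix $H'$ by one new block, whose
first column is $h$. The other bits of this block will stay zero, so we write error vectors for $H'$ as $(c,e)$
with $c\in\F$. Then $H'(1,e_0)=s$.

Let $\tau=1/16$, and choose $\omega\in\{\pm1,\pm i\}$ uniformly. Give $c$ the state
$(|1\rangle+\tau\omega|0\rangle)/\sqrt{1+\tau^2}$. Give each old block the state whose amplitudes are the square
roots of its probabilities under $\mathcal{P}_0$. Let $\mathcal{P}$ be the distribution of $(\omega,\xi,y)$, where
$y$ is the output of the device for $H'$ on these states. It depends only on $H$ and $h$. Let $\mathcal{B}$ be the
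same distribution when the input is the basis state $(1,e_0)$.

The Sampler gives circuits for distributions $\tilde{\mathcal{P}}$ and $\tilde{\mathcal{B}}$, each within
$2\epsilon$ of its target in $\ell_1$ norm. Put $K=(1+\tau^2)/\pi\leq2^{r-29}$. Using Lemma \ref{cover}, accept if
$\Cov_K(\tilde{\mathcal{B}},\tilde{\mathcal{P}})\geq1-2^{-10}$, and reject if it is at most $1-3\cdot2^{-10}$.

\medskip\noindent\emph{The ideal distributions.}
Write $\varphi=\varphi_{(1,e_0)}$. On the outcomes with $\syn(y)=s$, the output state times $\sqrt K$ is
\[
\sum_{e:\,He=He_0}\sqrt{\frac{\mathcal{P}_0(e)}{\pi}}\,\varphi_{(1,e)}
+\tau\omega\sum_{e:\,He=s}\sqrt{\frac{\mathcal{P}_0(e)}{\pi}}\,\varphi_{(0,e)} .
\]
Write this as $\varphi+S$ in the null case. In the planted case write it as $\varphi+\tau\omega\varphi'+S$, where
$\varphi'=\varphi_{(0,e_1)}$.

Each candidate term of $S$ is present with probability $2^{-r}$ over $(H,s,e_0)$. By orthonormality, $\|S\|$ does not
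depend on $\omega$ or $\xi$, and $\E\|S\|^2\leq2\cdot2^{-r}/\pi\leq2^{-29}$. So $\|S\|\leq2^{-12}$, except with
probability $1/32$. The function $x\mapsto\min(|a|^2,|x|^2)$ has Lipschitz constant $2|a|$. Deleting $S$ therefore
changes $\Cov_K(\mathcal{B},\mathcal{P})$ by at most $2\|S\|\leq2^{-11}$.

With $S$ deleted, $\Cov_K$ equals $1$ in the null case. In the planted case it falls short of $1$ by
\begin{align*}
\E_{\omega,\xi}\sum_y\bigl(|\varphi|^2-|\varphi+\tau\omega\varphi'|^2\bigr)_+
&\geq2\tau\E_{\omega,\xi}\sum_y\bigl(-\mathrm{Re}(\omega\overline{\varphi}\varphi')\bigr)_+-\tau^2\\
&\geq\frac\tau2\E_\xi\sum_y|\varphi||\varphi'|-\tau^2\ \geq\ \frac\tau8-\tau^2=2^{-8}.
\end{align*}
Here we used $\E_\omega(-\mathrm{Re}(\omega x))_+\geq|x|/4$, and then the third condition of Definition
\ref{device}. That condition applies because $H'(0,e_1)=s=H'(1,e_0)$.

\medskip\noindent\emph{The errors of the Sampler.}
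Let $\mathrm{err}(h,s)$ be the sum of $|\tilde{\mathcal{P}}-\mathcal{P}|$ over the triples with $\syn(y)=s$. Since
$\mathcal{B}$ is supported on these triples,
\[
\bigl|\Cov_K(\tilde{\mathcal{B}},\tilde{\mathcal{P}})-\Cov_K(\mathcal{B},\mathcal{P})\bigr|
\leq2\epsilon+K\,\mathrm{err}(h,s).
\]
For fixed $H$ and $h$, we have $\sum_s\mathrm{err}(h,s)\leq2\epsilon$. Call $(h,s)$ \emph{bad} if
$K\,\mathrm{err}(h,s)>2^{-12}$. By Markov's inequality, for every $H$ at most a fraction $2^{-16}\epsilon$ of all
pairs is bad. For any other pair, the difference above is at most $2^{-11}$.

Our pair $(h,s)$ is not uniform, but it is close enough. Let $d_H(s)=2^r\Pr_{e\in\mathcal{E}}[He=s]$, and let
$\Gamma_H\geq1$ be the mean of $d_H(s)^2$ over uniform $s$. Two distinct vectors have the same syndrome with
probability $2^{-r}$, so
\[
\E_H\Gamma_H\leq1+2^r/|\mathcal{E}|\leq2^{32}/\gamma .
\]
Given $H$, the density of $(h,s)$ with respect to the uniform distribution is $d_H(s+h)$ in the null case, and
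$d_H(s)d_H(s+h)$ in the planted case. Both have $L^2$ norm at most $\Gamma_H$. By Cauchy--Schwarz, our pair is bad
with probability at most $(2^{32}/\gamma)\sqrt{2^{-16}\epsilon}=1/16$.

\medskip\noindent\emph{Conclusion.}
Except with probability $3/32$, the quantity $\Cov_K(\tilde{\mathcal{B}},\tilde{\mathcal{P}})$ is at least
$1-2^{-10}$ in the null case. Except with the same probability, it is at most $1-2^{-8}+2^{-10}=1-3\cdot2^{-10}$ in
the planted case. The advantage is thus at least $13/16$. Some fixed $e_0$ does as well, and gives a polynomial-size
nondeterministic circuit that breaks the generator.
\end{proof}

\section{Putting it All Together}\label{sec-summary}

\begin{proof}[Proof of Theorem \ref{main-boson}]
Suppose BosonSampling has a Sampler with error $2^{-57}\gamma^2$. Rounding the matrix of Theorem \ref{optical} adds an
exponentially small error, so the output distributions of that device have a Sampler with error $2^{-56}\gamma^2$. By
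Theorem \ref{transfer}, the decoding generator is not secure. Recall that $\gamma=1$ for regular noise and
$\gamma\geq1/(n+1)$ for fixed weight. For constant-depth circuits, use Theorem \ref{shallow} in place of Theorem
\ref{optical}.
\end{proof}

Thus the hardness of approximate Quantum Fourier Sampling follows from a weak form of Rudich's conjecture:

\begin{conjecture}\label{conj-super}
Some polynomial-time $g:\{0,1\}^n\to\{0,1\}^{n+1}$ is a secure generator.
\end{conjecture}

The hardness of approximate BosonSampling, and of approximate sampling from constant-depth circuits, follows from one
concrete instance of the same belief:

\begin{conjecture}\label{conj-decoding}
For regular noise of some constant block size, or for noise of some fixed weight $t(n)$, the decoding generator is secure.
\end{conjecture}

In words, there is no short certificate, even one that is only usually sound, that a random word is far from a random
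linear code. For noise of a small constant rate, we know of no nondeterministic attack of subexponential size.

We should be clear about what has not been shown. We do not derive hardness from the non-collapse of the $\PH$, and we do
not prove the average-case conjectures of \cite{AA} or \cite{FU}. Our assumptions are stronger than ordinary cryptographic
security of the same generators, and stronger than their demi-bit versions. The hard interferometers are structured, so
Theorem \ref{main-boson} rules out a sampler for all matrices $A$, which is the kind considered in the main theorem of
\cite{AA}. It does not rule out a sampler that works only for Haar-random ones. The polynomials and constants in the
construction are also far from practical.

It would be interesting to base the hardness of BosonSampling on Conjecture \ref{conj-super} alone, or on the subset-sum
generator that Rudich proposed. It would be more interesting still to find a classical planted problem that can be hidden
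in a Haar-random interferometer.

\appendix

\section{Computation of the Second Moment of an Amplitude}

In this section we prove the lemma used in Section \ref{sec-eraser}. It says that, on average, the interferometer
(\ref{scramble}) sees only how many photons have each label.

Split the input modes of an Eraser into active and inactive ones. Let $\Psi$ be a homogeneous polynomial in the active
modes, and let $\Phi$ be one in the inactive modes. For a count vector $\nu=(\nu_h)_h$, put $\nu!=\prod_h\nu_h!$. Let
$\lambda_\Psi(\nu)$ be the sum of $|\Psi_\alpha|^2\alpha!$ over the monomials $\alpha$ with count vector $\nu$.

\begin{lemma}\label{second}
Let $y$ be a collision-free outcome, and let $A$ be its amplitude on the input $\Phi\Psi$. Condition on $\iota$ and on
the $\zeta$'s of the inactive modes.
\begin{enumerate}
\item $A$ is a polynomial in independent variables, each uniform on the unit disc and each belonging to an active mode.
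Its degree in the variables of any set of modes is at most the degree of $\Psi$ in those modes.
\item $\E|A|^2=\sum_\nu\lambda_\Psi(\nu)\,\kappa_\nu$, where the numbers $\kappa_\nu\geq0$ do not depend on $\Psi$.
\end{enumerate}
Moreover, for any unit input state with at most $N$ photons, the expected probability of an outcome that is not
collision-free is at most $N^2/m$.
\end{lemma}
\begin{proof}
Let the $p$-th detected photon be in the mode $(h_p,a_p,o_p,t_p)$. By the chain rule,
$A=\bigl(\prod_p\partial_p\bigr)(\Phi\Psi)$, where
\[
\partial_p=\frac1{\sqrt{m\mu}}\sum_{i\text{ of label }h_p}\zeta_{i,a_p,o_p}\,\mathsf{W}_{t_p,\iota(i)}\,
\frac{\partial}{\partial X_i}.
\]
Since $y$ is collision-free, the variables $\zeta_{i,a_p,o_p}$ are independent. Each has mean $0$ and mean square modulus
$1/2$.

Let $d$ be the degree of $\Psi$. For a set $P$ of detected photons, write $\partial_P=\prod_{p\in P}\partial_p$. By the
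Leibniz rule,
\[
A=\sum_{|P|=d}(\partial_{P^c}\Phi)(\partial_P\Psi).
\]
The first factor is fixed by the conditioning. The second is a sum over the ways of assigning to each $p\in P$ an active
mode of label $h_p$. An assignment that uses each mode $i$ exactly $\alpha_i$ times contributes
$\pm(m\mu)^{-d/2}\alpha!\,\Psi_\alpha$ times a product of $d$ distinct variables. This proves the first claim.

Different assignments, for the same or different $P$, give different products, and these are orthogonal. If $P$ has count
vector $\nu$, then each $\alpha$ with count vector $\nu$ arises from $\nu!/\alpha!$ assignments. Hence
\[
\E|\partial_P\Psi|^2=(2m\mu)^{-d}\,\nu!\,\lambda_\Psi(\nu).
\]
The second claim follows, with $\kappa_\nu$ equal to $(2m\mu)^{-d}\nu!$ times the sum of $|\partial_{P^c}\Phi|^2$ over the
sets $P$ with count vector $\nu$.

For the last claim, make every mode active. A collision-free outcome with count vector $\nu$ then has expected probability
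$(2m\mu)^{-d}\nu!\,\lambda_\Psi(\nu)$. There are $\prod_h\binom{m}{\nu_h}(2\mu)^{\nu_h}$ such outcomes. Their total expected
probability, over all $\nu$, is
\[
\sum_\nu\lambda_\Psi(\nu)\prod_h\prod_{j<\nu_h}\Bigl(1-\frac jm\Bigr)\geq1-\frac{N^2}m .\qedhere
\]
\end{proof}

\end{document}
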